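\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fX}{\mathfrak{X}}
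\newcommand{\bK}{\mathbf{K}}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Pic}{Pic}

\title[Stable cohomology of moduli spaces on cubic threefolds]{Tautological classes and stable cohomology for moduli spaces on cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the moduli stacks of semistable objects in the Kuznetsov component of a smooth cubic threefold. For every numerical class, we prove that the integral cohomology is torsion free and generated by tautological classes. These classes satisfy no relations in a range of degrees proportional to the square root of the dimension, and this order of growth is optimal. For large primitive classes we compute, in a similar range, the cohomology of every fibre of the Abel--Jacobi map. In particular, the Fano varieties which arise as general fibres have Picard group $\ZZ$ and the same intermediate Jacobian as the cubic.
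\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The topology of the moduli spaces of vector bundles on a curve has served as a model for many other moduli problems. For coprime rank and degree, Atiyah and Bott \cite{AB} proved that the cohomology is torsion free, that it is generated by characteristic classes of the universal bundle, and that these classes are independent in low degrees. The fibres of the determinant map are Fano varieties of Picard number one, and their intermediate Jacobian is the Jacobian of the curve; in rank two the last statement is due to Mumford and Newstead \cite{MN}.

Let $Y\subset\mathbf{P}^4$ be a smooth complex cubic threefold, with intermediate Jacobian $J$. Its derived category contains a subcategory $\Ku(Y)$, introduced by Kuznetsov \cite{Ku}, which resembles the derived category of a curve of genus five. Stability conditions on $\Ku(Y)$ were constructed in \cite{BMMS,BLMS}, and Pertusi and Yang \cite{PY} proved that the moduli spaces of stable objects are smooth. We write $\fM(v)$ for the stack of semistable objects of class $v\neq0$, $M(v)$ for its moduli space, and we put $|v|=\sqrt{-\chi(v,v)}$. Li, Lin, Pertusi and Zhao \cite{LLPZ} developed the analogy with curves. They showed that for primitive $v$ the space $M(v)$ is a non-empty irreducible smooth projective variety of dimension $|v|^2+1$. They also showed that, apart from the smallest cases, the general fibre of the Abel--Jacobi map $\AJ\colon M(v)\to J$ is a Fano variety.

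The problem treated here is whether the theorems on curves recalled above hold for these varieties. To our knowledge, their cohomology has been described only for a few small classes, by means of explicit models: the Fano surface of lines \cite{CG,BMMS}, the blow-up of the theta divisor \cite{BBF}, and the moduli space of minimal instantons \cite{Dr}. Two tools which are used for curves are missing. The stack of all objects of a heart need not be smooth, and $J$ does not act on $M(v)$.

Let $\bK=BU^2\times U^{10}$ and $R=H^*(\bK,\ZZ)$. This ring is the tensor product of a polynomial ring with two generators in each positive even degree and an exterior algebra with ten generators in each odd degree. The K\"unneth factors of the universal object define a map $\fM(v)\to\bK$, and so a ring homomorphism $\kappa_v\colon R\to H^*(\fM(v),\ZZ)$ (see Section~\ref{Sec:Taut}).

\begin{thm}\label{t:Gen}
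For every $v\neq 0$, the ring $H^*(\fM(v),\ZZ)$ is torsion free and $\kappa_v$ is surjective.
\end{thm}

The proof is in Section~\ref{Sec:Gen}. It uses the decomposition of the diagonal of Ellingsrud and Str{\o}mme \cite{ES} and Beauville \cite{Be95}, in the integral form found by Markman \cite{Ma}. We apply it to spaces of framed objects, similar to the smooth models of Engel and Reineke \cite{ER}. On these spaces the diagonal is the zero locus of a section of a bundle of homomorphisms, as in the work of Cerulli Irelli, Esposito, Franzen and Reineke on quiver Grassmannians \cite[Sec.~4]{CEFR}. An argument of B\"ulles \cite{Bu} then gives the following.

\begin{cor}\label{c:Motive}
If $v$ is primitive, the rational Chow motive of $M(v)$ is of abelian type. If moreover $Y$ is very general, then $M(v)$ satisfies the Hodge conjecture.
\end{cor}

Next we turn to the relations.

\begin{thm}\label{t:Stable}
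For every $v\neq0$, the map $\kappa_v$ is an isomorphism in all degrees $k<|v|/2$. It has a non-zero kernel in some degree $k\leq 4|v|+2$.
\end{thm}

\begin{cor}\label{c:Betti}
In degrees $k<|v|/2$, the Betti numbers of the moduli space of stable objects of class $v$ are the coefficients of
$$
(1-t^2)\prod_{i\geq1}\frac{(1+t^{2i-1})^{10}}{(1-t^{2i})^2}=1+10t+46t^2+140t^3+\cdots .
$$
\end{cor}

These statements are proved in Section~\ref{Sec:Stable}. They are the counterpart for $\Ku(Y)$ of the stabilization conjectured by Coskun and Woolf for sheaves on surfaces \cite{CW}.

For a curve, the determinant map is a fibre bundle, because one can tensor with line bundles. Our main result says that, in a range of degrees, the Abel--Jacobi map behaves in cohomology like a trivial fibre bundle. The fibres $M_j(v)=\AJ^{-1}(j)$ are not assumed to be smooth or general.

\begin{thm}\label{t:Fibres}
There is a constant $n_0=n_0(Y)$ such that the following hold for all primitive $v$ with $|v|\geq n_0$, in all degrees $k\leq|v|/3$.
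\begin{enumerate}
\item The sheaf $R^k\!\AJ_*\ZZ$ on $J$ is constant.
\item For every $j\in J$, the restriction $H^*(M(v),\ZZ)\to H^*(M_j(v),\ZZ)$ is surjective, and its kernel is the ideal generated by $H^1(M(v),\ZZ)$.
\end{enumerate}
In particular, in these degrees $H^*(M_j(v),\ZZ)$ is free, with Poincar\'e series
$$
\frac{1}{1-t^2}\prod_{i\geq2}\frac{(1+t^{2i-1})^{10}}{(1-t^{2i})^2}=1+t^2+10t^3+3t^4+20t^5+\cdots .
$$
\end{thm}

\begin{cor}\label{c:Fano}
Let $v$ be primitive, with $|v|$ sufficiently large.
\begin{enumerate}
\item Every smooth fibre $M_j(v)$ has Picard group $\ZZ$, and there is an isomorphism of Hodge structures $H^3(M_j(v),\ZZ)\cong H^3(Y,\ZZ)$.
\item The map $\fM(v)\to\bK$ induces isomorphisms on $\pi_k$ for $k\leq|v|/3-2$.
\end{enumerate}
\end{cor}

Part (2) is a statement of the type conjectured by Atiyah and Jones for instantons \cite{AJ}. The constant $n_0$ is not made explicit. Our results do not determine the Picard group of the fibres when $|v|<n_0$, nor the Betti numbers outside the stated ranges.

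Let us describe what replaces the action of $J$ (see Section~\ref{Sec:Triangles}). We choose a small class $a$, roughly orthogonal to $v$, and consider exact triangles
$$
A\longrightarrow E\longrightarrow C\longrightarrow A[1]
$$
of semistable objects of classes $a$, $v$ and $v-a$. Extensions between stable objects are also the main tool of \cite{LLPZ}, where they lead to stable birational equivalences. We prove that, for fixed $A$, the stack of such triangles is a vector bundle over both $\fM(v)$ and $\fM(v-a)$, up to closed subsets of codimension at least $|v|/5$. Letting $A$ vary then translates the Abel--Jacobi map without changing its low degree direct images.

\section{Generalities}\label{Sec:Generalities}

We work over $\CC$. The cohomology of a stack is that of its topological realization, with integer coefficients unless otherwise stated.

\subsection{The Kuznetsov component}
Let $\Ku(Y)\subset D^b(Y)$ be the subcategory of objects $E$ with $\RHom(\cO,E)=\RHom(\cO(1),E)=0$. Its Serre functor $S$ sends $E$ to the shift by one of the left mutation of $E(1)$ through $\cO$, and $S^3\cong[5]$ \cite{Ku}. The numerical Grothendieck group $\Lambda$ has rank two. The ideal sheaf $I_l$ of a line $l\subset Y$ lies in $\Ku(Y)$, and its class $\alpha$ satisfies $\chi(\alpha,\alpha)=-1$ \cite{BMMS}.

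Let $\sigma=(\cP,Z)$ be one of the stability conditions of \cite{BLMS}. By \cite{PY}, the sheaves $I_l$ are stable of the same phase, and $S$ preserves the $\widetilde{\mathrm{GL}}{}_2^+(\mathbb{R})$--orbit of $\sigma$. Moving $\sigma$ in this orbit does not change the semistable objects. Since $S^3\cong[5]$, we may assume that
$$
S\,\cP(\phi)=\cP(\phi+\tfrac53),\qquad Z(Sv)=e^{-i\pi/3}Z(v),\qquad Z(\alpha)=1,\qquad I_l\in\cP(0).
$$
By a \emph{class} we mean a non-zero $v\in\Lambda$ together with a real number $\phi(v)$ such that $Z(v)=|Z(v)|e^{i\pi\phi(v)}$. The Euler form is invariant under $S$, so $\chi(a,b)=\mathrm{Re}(\lambda Z(a)\overline{Z(b)})$ for some $\lambda\in\CC$. The identities $\chi(a,b)=\chi(b,Sa)$ and $\chi(\alpha,\alpha)=-1$ determine $\lambda$. We find that $|Z(v)|=|v|$ and
\begin{equation}\label{Eq:Euler}
\chi(a,b)=-|a|\,|b|\,\ell\big(\phi(a)-\phi(b)\big),\qquad \ell(t):=\tfrac{2}{\sqrt3}\sin\big(\pi(t+\tfrac13)\big).
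\end{equation}
Every class has $|v|\geq1$. The class $\beta=S^{-1}\alpha$ has $Z(\beta)=e^{i\pi/3}$, and $\chi$ is unimodular on the span of $\alpha,\beta$; so they form a basis of $\Lambda$. We will use the estimates
\begin{equation}\label{Eq:Ell}
\ell\geq1\ \text{ on }[0,\tfrac13],\qquad \ell\geq\gamma:=\ell(\tfrac35)>\tfrac15\ \text{ on }[-\tfrac4{15},\tfrac35].
\end{equation}
We denote by $\phi^+$ and $\phi^-$ the largest and smallest phase of the Harder--Narasimhan (HN) factors of an object. By Serre duality,
\begin{equation}\label{Eq:Vanishing}
\Ext^i(A,B)\neq0\ \Longrightarrow\ \phi^-(A)\leq\phi^+(B)+i\ \text{ and }\ \phi^-(B)+i\leq\phi^+(A)+\tfrac53 .
\end{equation}

\subsection{Moduli stacks}
Objects of $\Ku(Y)$ without negative self-extensions form an algebraic stack, locally of finite type \cite{Li}. It is smooth at $E$ if $\Ext^2(E,E)=0$. We use the following results.
\begin{itemize}
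\item In a family of objects of $\Ku(Y)$, stability is an open condition, $\phi^+$ is upper semicontinuous and $\phi^-$ is lower semicontinuous. The objects of $\cP(\phi(v))$ of class $v$ form an open substack $\fM(v)$ of finite type, which has a proper good moduli space $M(v)$ \cite[Sec.~20, 21 and 26]{BLMNPS}, \cite[Sec.~7]{AHLH}.
\item The stack $\fM(v)$ is non-empty. If $v$ is primitive then $M(v)$ is a smooth projective variety, and if moreover $|v|$ is large then the Abel--Jacobi map is surjective and its general fibre is a Fano variety \cite{LLPZ}.
\end{itemize}
For primitive $v$, semistable objects are stable, and $\chi(x,v)=1$ for some $x\in\Lambda$. Hence $M(v)$ carries a universal object and $\fM(v)\cong M(v)\times B\Gm$.

\subsection{Lines and the Abel--Jacobi map}
Fix a line $l_0$. For $E\in\Ku(Y)$ let $\AJ(E)\in J$ be the Abel--Jacobi invariant of the cycle $c_2(E)-d\,l_0$, where $d$ is the degree of $c_2(E)$. This defines a morphism on the base of any family over a smooth scheme. Since $\Pic(Y)=\ZZ$, we have
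\begin{equation}\label{Eq:AJ}
\AJ(E)=\AJ(A)+\AJ(C)+\mathrm{const},\qquad \AJ(SE)=-\AJ(E)+\mathrm{const}
\end{equation}
for every exact triangle $A\to E\to C\to A[1]$; the constants depend only on the numerical classes. Let $F$ be the Fano surface of lines on $Y$. Clemens and Griffiths \cite{CG} proved that $l\mapsto\AJ(I_l)$ is an Albanese map of $F$. In particular $H^1(J)\cong H^1(F)$, the map $\pi_1(F)\to\pi_1(J)$ is onto, and the differences of points of the image of $F$ generate the group $J$.

\begin{lem}\label{l:Families}
Let $a=\alpha$ with $\phi(a)=0$, or $a=\alpha+\beta$ with $\phi(a)=\frac16$. Over $T=F\setminus\{l_0\}$ there is a family $(A_l)_{l\in T}$ of objects of $\fM(a)$ such that $\AJ(A_l)=\AJ(I_l)+\mathrm{const}$.
\end{lem}

\begin{proof}
For $a=\alpha$ take $A_l=I_l$. Otherwise let $B=S^{-1}I_{l_0}[2]$, a stable object of class $\beta$ and phase $\frac13$. For $l\neq l_0$ we have $\Ext^2(B,I_l)=\Hom(I_l,I_{l_0})^*=0$. By \eqref{Eq:Euler} and \eqref{Eq:Vanishing}, $\RHom(B,I_l)$ is one-dimensional and lies in degree one. So the non-split extensions $I_l\to A_l\to B$ form a family over $T$.

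The HN factors of $A_l$ have phases in $[0,\frac13]$, so their classes are non-negative integral combinations of $\alpha$ and $\beta$. If $A_l$ were unstable, its first HN factor would be stable of class $\beta$. It has no non-zero map to $I_l$, so it would map isomorphically onto $B$ and split the extension. The last claim follows from \eqref{Eq:AJ}.
\end{proof}

\subsection{Tautological classes}\label{Sec:Taut}
The cohomology of $Y$ is torsion free, and its odd part is $H^3(Y)\cong\ZZ^{10}$. Hence the topological $K$--groups of $Y$ are free, and $\ch$ identifies $K^1(Y)$ with $H^3(Y)$. Choose a basis $x_3,\dots,x_{12}$ of $K^1(Y)$. The classes $x_1=\alpha$, $x_2=\beta$, $[\cO]$, $[\cO(1)]$ have a unimodular Euler matrix, so they form a basis of $K^0(Y)$.

Let $\cE$ be a family of objects of $\Ku(Y)$ of class $v$ over a stack $\fX$. The realization of the stack of perfect complexes is $\ZZ\times BU$ \cite{Bl}, so $\cE$ has a class in
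$$
K^0(Y\times\fX)=K^0(Y)\otimes K^0(\fX)\ \oplus\ K^1(Y)\otimes K^1(\fX).
$$
Let $e_i$ be the coefficient of $x_i$. The ranks of $e_1,e_2$ are the coordinates of $v$. The classifying maps of $e_1,\dots,e_{12}$ form a map $\fX\to\bK$, compatible with pull-back of families. We write $\kappa\colon R\to H^*(\fX)$ for the induced homomorphism. The algebra $R\otimes\QQ$ is freely generated, as a graded commutative algebra, by the components of positive degree of the twelve Chern characters.

Suppose that $\fX$ is a smooth projective variety. Then algebraic and topological push-forward along $Y$ agree \cite{BFM}. The vanishing of $\RHom(\cO,\cE)$ and $\RHom(\cO(1),\cE)$ forces the coefficients of $[\cO]$ and $[\cO(1)]$ to vanish, and so
\begin{equation}\label{Eq:Kunneth}
[\cE]=\textstyle\sum_{i=1}^{12}x_i\boxtimes e_i .
\end{equation}

\subsection{Two lemmas}
The first one is the standard vanishing of local cohomology on a smooth stack.

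\begin{lem}\label{l:Purity}
Let $\fX$ be a smooth stack of finite type, and let $\fX^\circ$ be the complement of a closed substack of codimension at least $c$. Then $H^k(\fX)\to H^k(\fX^\circ)$ is bijective for $k\leq2c-2$. The same holds after intersecting with an open subset for the analytic topology.
\end{lem}

For an open interval $I$ of length at most $\frac13$ which contains $\phi(v)$, let $\fU_I(v)$ be the open substack of objects of class $v$ whose HN factors have phases in $I$.

\begin{lem}\label{l:HN}
The stack $\fU_I(v)$ is smooth, of finite type and of pure dimension $|v|^2$. Its non-stable objects form a closed substack of codimension at least $|v|-1$.
\end{lem}

\begin{proof}
By \eqref{Eq:Vanishing}, two objects with phases in $I$ have only $\Hom$ and $\Ext^1$ between them. This gives smoothness and the dimension. A non-stable object has a filtration with $r\geq2$ semistable factors of classes $v_1,\dots,v_r$, listed from the subobject upwards, with $\phi(v_1)\geq\dots\geq\phi(v_r)$ in $I$. There are finitely many such sequences of classes with sum $v$. For each of them, the stack of filtered objects is an iterated vector bundle stack over $\prod_i\fM(v_i)$. It is of finite type, and its dimension is
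\begin{equation}\label{Eq:Filtered}
-\sum_{i\leq j}\chi(v_j,v_i)=|v|^2+\sum_{i<j}\chi(v_i,v_j)\leq|v|^2-\sum_{i<j}|v_i||v_j|
\end{equation}
by \eqref{Eq:Euler} and \eqref{Eq:Ell}. Since $|v_i|\geq1$, the last sum is at least $\sum_i|v_i|-1\geq|v|-1$. The forgetful map to $\fU_I(v)$ is representable, so the same bound holds for its image.
\end{proof}

\section{Proof of Theorem~\ref{t:Gen}}\label{Sec:Gen}

Fix a class $v$ and put $\phi=\phi(v)$. By Lemma~\ref{l:Families} and the action of $S$, every number in $\frac16\ZZ$ is the phase of a semistable object whose class has length $1$ or $\sqrt3$. Choose such an object $G$ with phase in $(\phi-1,\phi-\frac23)$. For $0\neq E\in\cP(\phi)$, the complex $\RHom(G,E)$ lies in degree zero by \eqref{Eq:Vanishing}, and is non-zero by \eqref{Eq:Euler}. So $\Hom(G,-)$ is exact and faithful on the abelian category $\cP(\phi)$. It defines a vector bundle $\cV$ on $\fM(v)$, of rank $\chi(G,v)\leq2|v|$.

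\begin{definition}
For $n\geq1$, let $\fV_n$ be the total space of $\cV^{\oplus n}$, that is, the stack of pairs $(E,s)$ with $E\in\fM(v)$ and $s\colon G^{\oplus n}\to E$. Let $P_n\subset\fV_n$ be the locus where $s$ does not factor through a proper subobject of $E$ in $\cP(\phi)$.
\end{definition}

\begin{prop}\label{p:Framed}
The locus $P_n$ is open in $\fV_n$, and it is a smooth proper algebraic space of pure dimension $n\chi(G,v)+|v|^2$. The map $H^k(\fM(v))\to H^k(P_n)$ is bijective for $k\leq2n-2$.
\end{prop}

\begin{proof}
The stack $\fV_n$ is affine over $\fM(v)$, so it has a good moduli space. This is again $M(v)$, because scalar automorphisms act on $\cV$ with weight one. We apply geometric invariant theory relative to $M(v)$ to the line bundle $\det\cV$ \cite[Sec.~5]{HL}; \'etale locally on $M(v)$ this is the theory for a reductive group acting on an affine scheme \cite{AHR}. It says that the semistable locus is open and has a good moduli space projective over $M(v)$. Moreover, a point is unstable precisely when it is the generic point of a map $[\mathbf{A}^1/\Gm]\to\fV_n$ for which $\det\cV$ has negative weight at the origin.

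By the Rees construction \cite[Sec.~7]{AHLH}, such a map is a finite decreasing filtration $(E_m)_{m\in\ZZ}$ of $E$ in $\cP(\phi)$ such that $s$ factors through $E_0$. The weight is $\sum_m m\dim\Hom(G,E_m/E_{m+1})$. If $(E,s)\in P_n$, then $E_0=E$ and the weight is non-negative. Otherwise, a proper subobject $E_0$ through which $s$ factors, together with $E_1=0$ and $E_{-1}=E$, gives a negative weight. So $P_n$ is the semistable locus.

Let $(E,s)\in P_n$ and $E'\in\cP(\phi)$. If $f\colon E\to E'$ satisfies $fs=0$, then $s$ factors through $\ker f$, and so $f=0$. That is,
\begin{equation}\label{Eq:Inj}
\Hom(E,E')\xrightarrow{\ -\circ s\ }\Hom(G^{\oplus n},E')\ \text{ is injective.}
\end{equation}
In particular $(E,s)$ has no non-trivial automorphisms. Hence $P_n$ is an algebraic space, equal to its good moduli space, and so it is proper. Smoothness and the dimension come from Lemma~\ref{l:HN}.

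The complement of $P_n$ is the image of the stack of triples $(E,E',s)$ with $E'\subsetneq E$ and $s\in\Hom(G^{\oplus n},E')$. By \eqref{Eq:Filtered} this stack has dimension at most $|v|^2+n(\chi(G,v)-1)$. So the complement has codimension at least $n$, and Lemma~\ref{l:Purity} applies.
\end{proof}

Write $P=P_n$, and let $(\cE_1,s_1)$, $(\cE_2,s_2)$ be the two universal pairs over $P\times P$. Below, $\RHom$ is taken along the fibres of $Y\times P\times P\to P\times P$. Let $\cN$ be the cone of
$$
-\circ s_1\colon\RHom(\cE_1,\cE_2)\longrightarrow\RHom(G^{\oplus n},\cE_2).
$$

\begin{lem}\label{l:Diagonal}
The complex $\cN$ is a vector bundle of rank $\dim P$, and the section of $\cN$ induced by $s_2$ has the diagonal $\Delta$ as its zero scheme.
\end{lem}

\begin{proof}
At each point, $\RHom(E_1,E_2)$ lies in degrees $0$ and $1$, and $\RHom(G^{\oplus n},E_2)$ lies in degree $0$. By \eqref{Eq:Inj} the fibres of the perfect complex $\cN$ lie in degree zero. So $\cN$ is a vector bundle, of rank $n\chi(G,v)-\chi(v,v)$.

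The section vanishes on an affine scheme over $P\times P$ if and only if, over that scheme, $s_2=fs_1$ for some $f\colon\cE_1\to\cE_2$. At each point $s_2$ then factors through the image of $f$, so $f$ is surjective in $\cP(\phi)$. Since the two objects have the same class, $f$ is an isomorphism. So the section vanishes exactly when the two families of pairs are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Gen}]
By Lemma~\ref{l:Diagonal}, the class $[\Delta]$ is the top Chern class of $\cN$. Choose a birational morphism $P'\to P$ with $P'$ smooth and projective. By \eqref{Eq:Kunneth}, the pull-back of $[\cN]$ to $K^0(P'\times P')$ is an integral combination of the classes $1\boxtimes e_j$ and $e_i^\vee\boxtimes e_j$. It is therefore pulled back from $\bK\times\bK$. Now $H^*(\bK\times\bK)=R\otimes R$, and $H^*(P\times P)\to H^*(P'\times P')$ is injective, the map having degree one. Hence
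$$
[\Delta]=\textstyle\sum_\mu p_1^*\kappa(y_\mu)\cdot p_2^*\kappa(z_\mu)
$$
for finitely many $y_\mu,z_\mu\in R$. For any $\xi\in H^*(P)$ we get
$$
\xi=p_{2*}\big(p_1^*\xi\cdot[\Delta]\big)=\sum_\mu\Big(\int_P\xi\cdot\kappa(y_\mu)\Big)\kappa(z_\mu).
$$
So $\xi$ lies in the image of $\kappa$. If $\xi$ is torsion, all the integrals vanish and $\xi=0$. The theorem follows from Proposition~\ref{p:Framed} by letting $n$ grow.
\end{proof}

\subsection{Proof of Corollary~\ref{c:Motive}}
For primitive $v$, the space $P=P_1$ is a projective bundle over $M(v)$. So it is projective, and the motive $h(M(v))$ is a summand of $h(P)$. We follow \cite{Bu}. Consider the classes in $\mathrm{CH}^*(P\times P)_\QQ$ which are sums of compositions of a correspondence from $P$ to some $Y^r$ with a correspondence from $Y^r$ to $P$. They form a subring for the intersection product: the product of classes which factor through $Y^r$ and $Y^{r'}$ factors through $Y^{r+r'}$. By Grothendieck--Riemann--Roch this subring contains the components of $\ch(\cN)$. By Lemma~\ref{l:Diagonal} it contains $[\Delta]$.

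Thus $h(P)$ is a summand of a finite sum of Tate twists of motives $h(Y^r)$. The motive of $Y$ is of abelian type \cite{GG}, which proves the first claim. The monodromy group on $H^3(Y)$ is Zariski dense in $\mathrm{Sp}_{10}$ \cite{Be86}. So for very general $Y$, invariant theory shows that the Hodge classes on $Y^r$ are polynomials in hyperplane classes and diagonals. The Hodge conjecture passes to summands of motives. \qed

\section{Proof of Theorem~\ref{t:Stable}}\label{Sec:Stable}

Let $\cI$ be the ideal sheaf of the universal line $\mathcal{L}\subset Y\times F$. Let $L$ be the line bundle of weight one on $B\Gm$, and put $u=c_1(L)$.

\begin{lem}\label{l:Lines}
For the family $\cI\boxtimes L$ over $F\times B\Gm$, the components of positive degree of $\ch(e_1),\dots,\ch(e_{12})$ are linearly independent in $H^*(F,\QQ)[u]$.
\end{lem}

\begin{proof}
Let $e_i'$ be the K\"unneth factors of $\cI$, so that $\ch(e_i)=\ch(e_i')\exp(u)$. It is enough to show that in each parity the terms of lowest degree of the $\ch(e_i')$ are independent.

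For $i\geq3$ the components of degree one of $\ch(e_i')$ are the coordinates of the component of $\ch_2(\cI)=-[\mathcal{L}]$ in $H^3(Y)\otimes H^1(F)$. They form a basis of $H^1(F,\QQ)$, by the theorem of Clemens and Griffiths.

The class $e_1'$ has rank one and $e_2'$ has rank zero, so it remains to see that $c_1(e_2')\neq0$. The component of $\ch(\cI)$ in $H^*(Y)\otimes H^2(F)$ is $\ch(\alpha)\otimes c_1(e_1')+\ch(\beta)\otimes c_1(e_2')$. Suppose that $c_1(e_2')=0$. Then $c_1(\cI)=0$ gives $c_1(e_1')=0$, and the whole component vanishes. But the correspondence $[\mathcal{L}]$ sends the square of the hyperplane class to the Pl\"ucker class of $F$, which is not zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Stable}]
By Theorem~\ref{t:Gen}, the map $\kappa_v$ is bijective in degree $k$ as soon as $b_k(\fM(v))$ is at least the rank of $R^k$. This condition is unchanged when $v$ is replaced by $Sv$. So we may assume $|\phi(v)|\leq\frac16$. The case $k=0$ is clear, so we may also assume $|v|>2$.

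Let $n$ be the largest integer smaller than $|v|/2$, and put $w=v-n\alpha$. Then $|\phi(w)-\phi(v)|<\frac16$. So there is an open interval $I$ of length $\frac13$ which contains $0$, $\phi(v)$ and $\phi(w)$. Fix $W\in\fM(w)$. Direct sum defines a morphism
\begin{equation}\label{Eq:Sum}
(F\times B\Gm)^n\longrightarrow\fU_I(v),\qquad(l_1,\dots,l_n)\longmapsto I_{l_1}\oplus\dots\oplus I_{l_n}\oplus W .
\end{equation}
Put $H=H^*(F\times B\Gm,\QQ)$. The Chern character is additive. So a free generator $y$ of $R\otimes\QQ$ is sent by \eqref{Eq:Sum} to
$$
\textstyle\sum_{m=1}^n1\otimes\dots\otimes\bar y\otimes\dots\otimes1\in H^{\otimes n},
$$
where $\bar y\in H^{>0}$ is the corresponding class of Lemma~\ref{l:Lines}, placed in position $m$.

Take a non-zero element of $R\otimes\QQ$ of degree $k\leq n$, and let $r\leq n$ be the largest number of factors in any of its monomials. The component of its image in $(H^{>0})^{\otimes r}\otimes1^{\otimes(n-r)}$ is the graded symmetrization of its part with $r$ factors. This is not zero, because the classes $\bar y$ are independent. Hence $R^k\to H^k(\fU_I(v))$ is injective for $k\leq n$. By Lemma~\ref{l:HN}, the complement of $\fM(v)$ in $\fU_I(v)$ has codimension at least $|v|-1>n$. Lemma~\ref{l:Purity} gives $H^k(\fU_I(v))=H^k(\fM(v))$ for $k\leq n$, which proves the first claim.

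For the second, let $\rho\leq2|v|$ be the rank of $\cV$. On the varieties $P'$ of Section~\ref{Sec:Gen} we have $[\cV]=\chi(G,\alpha)e_1+\chi(G,\beta)e_2$, and the two coefficients are not both zero. The Chern class $c_{\rho+1}$ of this combination is a non-zero element of $R^{2\rho+2}$. It vanishes on every $P'$, and so on $\fM(v)$.
\end{proof}

\begin{rem}\label{r:H1}
For $|v|>2$, the map $\AJ^*\colon H^1(J)\to H^1(\fM(v))$ is bijective. By \eqref{Eq:AJ} we may assume $|\phi(v)|\leq\frac16$. Pulling back further to the first factor $F$ of \eqref{Eq:Sum} gives the isomorphism $H^1(J)\cong H^1(F)$. So $\AJ^*$ is a split injection between free groups of rank ten.
\end{rem}

\subsection{Proof of Corollary~\ref{c:Betti}}
Let $\fM^s\subset\fM(v)$ be the stable locus and $M^s$ its moduli space. If $\fM^s\neq\fM(v)$, then $|v|\geq2$, and by Lemma~\ref{l:HN} the complement has codimension at least $|v|-1>k$. So $H^k(\fM^s)=H^k(\fM(v))$. The map $\fM^s\to M^s$ is a $\Gm$--gerbe on which $\det\cV$ has non-zero weight. By the Leray--Hirsch theorem, $H^*(\fM^s,\QQ)\cong H^*(M^s,\QQ)[u]$ with $u$ of degree two. Now apply Theorem~\ref{t:Stable}. \qed

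\section{Correspondences induced by exact triangles}\label{Sec:Triangles}

Put $\delta=\frac1{100}$. For a class $w$ we write $\fU(w)$ for $\fU_I(w)$ with $I=(\phi(w)-2\delta,\phi(w)+2\delta)$.

\subsection{Maps from a small object to a large one}
The following estimate is the key step. Its proof factors a map through an object of bounded size, for which the deformation problem is unobstructed.

\begin{lem}\label{l:BN}
Let $a$ be a class. There is a constant $c$, depending only on $Y$ and $a$, such that the following hold for every $A\in\fM(a)$ and every class $w$. Put $\phi=\phi(w)$ and $g=\phi-\phi(a)$, and consider the stack of pairs $(E,f)$ with $E\in\fU(w)$ and $f\in\Hom(A,E)$.
\begin{enumerate}
\item If $g\in[\frac1{15},\frac4{15}]$, the locus where $f\neq0$ has dimension at most $|w|^2-\gamma|w|+c$.
\item If $g\in[\frac25,\frac35]$, the locus where $E$ is semistable and the cone of $f$ does not lie in $\cP([\phi,\phi+\delta))$ has dimension at most $|w|^2+\chi(a,w)-\gamma|w|+c$.
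\end{enumerate}
\end{lem}

\begin{proof}
Put $s=\phi+2\delta$ in case (1) and $s=\phi$ in case (2). Let $(E,f)$ lie in the locus in question, so that $\phi^+(E)\leq s$. The cone $N$ of $f$ has $\phi^+(N)\leq\phi-g+1$. Its HN filtration gives a triangle $N'\to N\to N''$, where $N'$ has phases at least $s+\delta$ and $N''$ has phases less than $s+\delta$.

\emph{Step 1: $N'$ has bounded size.} Consider the heart $\cA=\cP((s,s+1])$. It contains $A[1]$, and $H^0_\cA(E)=0$. So $H^0_\cA(N)$, the part of $N$ with phases greater than $s$, is a subobject of $A[1]$ in $\cA$. The function $\mathrm{Im}(e^{-i\pi s}Z)$ is additive and non-negative on $\cA$. If $w_i$ are the classes of the HN factors of $N'$, it follows that
$$
\textstyle\sum_i|w_i|\sin\big(\pi(\phi(w_i)-s)\big)\leq|a| .
$$
Since $\phi(w_i)-s\in[\delta,1-\delta]$, we get $\sum_i|w_i|\leq|a|/\sin(\pi\delta)$. The phases $\phi(w_i)$ lie in $[\phi(a),\phi(a)+1]$. So there are finitely many possible HN types for $N'$, independently of $w$.

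\emph{Step 2: factorization.} The octahedral axiom gives an object $B$ and exact triangles
$$
A\xrightarrow{\ \iota\ }B\longrightarrow N'\longrightarrow A[1],\qquad B\xrightarrow{\ b\ }E\longrightarrow N''\longrightarrow B[1],\qquad f=b\iota .
$$
By Step 1, $B$ is an iterated extension of boundedly many objects from finitely many stacks of finite type. So there is a scheme $D$ of finite type, depending only on $a$, with a family of morphisms $\iota_d\colon A_d\to B_d$ in which all our morphisms $\iota$ occur.

The first triangle gives $\phi^-(B)\geq\phi-g$, and the second gives $\phi^+(B)\leq s$. By \eqref{Eq:Vanishing},
\begin{equation}\label{Eq:Good}
\Ext^i(B,E)=0\ \text{ for }i\neq0,1,\qquad \Ext^2(N'',E)=0 .
\end{equation}
The second vanishing says that composition with $b$ maps $\Ext^1(E,E)$ onto $\Ext^1(B,E)$.

\emph{Step 3: dimension for fixed $B$.} Let $V\to\fU(w)$ be a smooth chart around $E$. By \eqref{Eq:Good}, near $E$ the complex $\RHom(B,\cE)$ is represented by a map of vector bundles $\partial\colon V_0\to V_1$. The scheme of pairs $(E,b)$ is the subscheme $\{\partial b=0\}$ of the total space of $V_0$. Modulo the image of $\partial$, the derivative of this equation along a tangent vector to $V$ is the composition of $b$ with its Kodaira--Spencer class. The Kodaira--Spencer map is onto $\Ext^1(E,E)$. So, at the points which satisfy \eqref{Eq:Good}, the equation has surjective differential. At these points the stack of pairs $(E,b)$ is smooth of dimension $|w|^2+\chi(B,w)$.

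\emph{Step 4: the Euler characteristic.} In case (1), $B\neq0$ because $f\neq0$. The phases of $B$ lie in $[\phi-\frac4{15},\phi+2\delta]$, so \eqref{Eq:Euler} and \eqref{Eq:Ell} give
$$
\chi(B,w)\leq-\gamma|w| .
$$
In case (2), all phases of $N$ are at least $\phi$, so the hypothesis means that $N'\neq0$. The phases of $N'$ lie in $[\phi+\delta,\phi+\frac35]$, and so
$$
\chi(B,w)=\chi(a,w)+\chi(N',w)\leq\chi(a,w)-\gamma|w| .
$$

Our locus is covered by the images of the pairs $(E,b)$ of Step 3, as $d$ varies in $D$ and an isomorphism $A\cong A_d$ is chosen. The lemma follows, with $c=\dim D+\max_A\dim\Hom(A,A)$.
\end{proof}

\begin{rem}\label{r:Dual}
The proof uses only \eqref{Eq:Euler}, \eqref{Eq:Vanishing}, deformation theory and boundedness. These are preserved by reversing all arrows and changing the sign of all phases. So the lemma also holds for maps $f\colon E\to A$, with $g=\phi(a)-\phi$. In part (2) one replaces the cone by the cocone, the interval by $(\phi-\delta,\phi]$, and $\chi(a,w)$ by $\chi(w,a)$.
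\end{rem}

\subsection{The stack of triangles}
Let $a$ and $(A_l)_{l\in T}$ be as in Lemma~\ref{l:Families}, and let $v$ be a class with
\begin{equation}\label{Eq:Gap}
\phi(v)-\phi(a)\in[\tfrac5{12},\tfrac7{12}] .
\end{equation}
Put $v'=v-a$. For $|v|$ large we have $0<\phi(v')-\phi(v)<\delta$, and hence $\phi(v')-\phi(a)\in[\frac25,\frac35]$. By \eqref{Eq:Vanishing}, for $E\in\fU(v)$ and $C\in\fU(v')$ the complexes $\RHom(A_l,E)$ and $\RHom(C,A_l[1])$ lie in degrees $0$ and $1$. Define open substacks
\begin{align*}
\fX&=\{(l,E)\mid\Ext^1(A_l,E)=0\}\subset T\times\fM(v),\\
\fX'&=\{(l,C)\mid\Ext^2(C,A_l)=0\}\subset T\times\fM(v') .
\end{align*}
Let $\fV\to\fX$ and $\fV'\to\fX'$ be the vector bundles with fibres $\Hom(A_l,E)$ and $\Ext^1(C,A_l)$. Both have dimension $2-\chi(v',v)$.

In the dg enhancement of $\Ku(Y)$, an exact triangle $A_l\to E\to C\to A_l[1]$ is determined by its first map, and also by its last map. So the triangles with $(l,E)\in\fX$ and $(l,C)\in\fX'$ form a stack $\fT$ which is open both in $\fV$ and in $\fV'$.

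\begin{prop}\label{p:Triangles}
For $|v|$ sufficiently large, each of the four open immersions
$$
\fX\subset T\times\fM(v),\qquad\fX'\subset T\times\fM(v'),\qquad\fT\subset\fV,\qquad\fT\subset\fV'
$$
has a complement of codimension at least $|v|/5$.
\end{prop}

\begin{proof}
Since $\gamma>\frac15$, it suffices to bound the codimensions below by $\gamma|v|-O(1)$, where the implied constant does not depend on $v$. By Remark~\ref{r:Dual} it is enough to treat $\fX'$ and $\fT\subset\fV$; for the other two, one uses $\Ext^1(A_l,E)^*=\Hom(E,SA_l[-1])$.

By Serre duality, $\Ext^2(C,A_l)^*=\Hom(S^{-1}A_l[2],C)$. The object $S^{-1}A_l[2]$ is semistable of phase $\phi(a)+\frac13$, so Lemma~\ref{l:BN}(1) applies to it, with $w=v'$. For $m\geq1$, let $\mathfrak{Z}_m\subset T\times\fU(v')$ be the locus where $\dim\Ext^2(C,A_l)=m$. The non-zero maps $S^{-1}A_l[2]\to C$ have $m$--dimensional fibres over $\mathfrak{Z}_m$. Therefore
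\begin{equation}\label{Eq:Zm}
\operatorname{codim}\mathfrak{Z}_m\geq m+\gamma|v|-O(1).
\end{equation}
This settles the case of $\fX'$.

Now take a point of $\fV\setminus\fT$, and let $C$ be the cone of the map $A_l\to E$. The points with $C\notin\cP([\phi(v),\phi(v)+\delta))$ have codimension at least $\gamma|v|-O(1)$, by Lemma~\ref{l:BN}(2). For the remaining points, $C$ lies in $\fU(v')$. Rotating the triangle identifies them with a locally closed substack of the stack of triples $(l,C,h)$ with $C\in\fU(v')$ and $h\in\Ext^1(C,A_l)$. There are two possibilities.

If $(l,C)\in\mathfrak{Z}_m$ with $m\geq1$, then $\dim\Ext^1(C,A_l)=m-\chi(v',a)$. By \eqref{Eq:Zm}, such triples form a stack of dimension at most
$$
2+|v'|^2-\chi(v',a)-\gamma|v|+O(1)=\dim\fV-\gamma|v|+O(1).
$$
Otherwise $\Ext^2(C,A_l)=0$ and $C$ is not semistable. By Lemma~\ref{l:HN}, such triples form a stack of dimension at most $\dim\fV-|v'|+1$.
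\end{proof}

\section{Proof of Theorem~\ref{t:Fibres}}\label{Sec:Fibres}

Let $v$ be primitive, with $|v|$ large, and put $N=\lfloor|v|/3\rfloor$. For a class $w$, let $\cF^k_w$ be the $k$--th direct image of $\ZZ$ under $\AJ\colon\fM(w)\to J$. Since $\fM(v)=M(v)\times B\Gm$ and $M(v)$ is projective, $\cF^k_v$ is constructible, with stalks $H^k(M_j(v)\times B\Gm)$.

\begin{prop}\label{p:Constant}
For $k\leq N$, the sheaf $\cF^k_v$ is constant.
\end{prop}

\begin{proof}
By \eqref{Eq:AJ} we may apply a power of $S$ and an even shift, and assume that $\phi(v)\in[\frac5{12},\frac34)$. Then one of the two classes $a$ of Lemma~\ref{l:Families} satisfies \eqref{Eq:Gap}. By \eqref{Eq:AJ}, on $\fT$ we have $\AJ(E)=\AJ(C)+\theta(l)$, where $\theta\colon T\to J$ is the restriction of an Albanese map of $F$.

Consider the morphism $\fT\to T\times J$ given by $(l,\AJ(C))$. For large $|v|$ we have $N\leq2|v|/5-2$. By Proposition~\ref{p:Triangles} and Lemma~\ref{l:Purity}, its direct images of degree $k\leq N$ can be computed on $T\times\fM(v)$, and also on $T\times\fM(v')$. This gives an isomorphism of sheaves on $T\times J$,
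\begin{equation}\label{Eq:Translate}
\mu^*\cF^k_v\cong\mathrm{pr}_J^*\,\cF^k_{v'},\qquad\text{where }\mu(l,j)=j+\theta(l).
\end{equation}

Restrict \eqref{Eq:Translate} to $\{l\}\times J$ and to $\{l'\}\times J$. We see that $\cF^k_v$ is isomorphic to its translate by $\theta(l)-\theta(l')$. These differences generate $J$. So the largest open set on which $\cF^k_v$ is locally constant is invariant under all translations. It is not empty, so $\cF^k_v$ is a local system.

Now restrict \eqref{Eq:Translate} to $T\times\{0\}$. We see that $\theta^*\cF^k_v$ is constant. Since $\pi_1(T)=\pi_1(F)$ maps onto $\pi_1(J)$, the local system $\cF^k_v$ is constant.
\end{proof}

Write $R=\bigwedge R^1\otimes R'$, where $R'$ is the subring generated by the standard generators of degree at least two. By Remark~\ref{r:H1}, $\kappa_v$ identifies $R^1$ with $H^1(J)$.

\begin{prop}\label{p:Fibre}
For $q\leq N$ and $j\in J$, the map $(R')^q\to H^q(M_j(v)\times B\Gm)$ is bijective.
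\end{prop}

\begin{proof}
We use the Leray spectral sequence of $\fM(v)\to J$, and denote its filtration by $L^\bullet$. By Proposition~\ref{p:Constant}, $E_2^{p,q}=H^p(J)\otimes H^q(M_j(v)\times B\Gm)$ for $q\leq N$. We argue by induction on $q$. Since $q+1<|v|/2$, the map $\kappa_v$ is bijective in degrees $q$ and $q+1$.

By induction, $E_2^{p,i}=\bigwedge^pR^1\otimes(R')^i$ for $i<q$, and these groups consist of permanent cycles. Hence, whenever $m-p<q$, the group $L^pH^m(\fM(v))$ is the image of
$$
\textstyle\bigoplus_{p'\geq p}\bigwedge^{p'}R^1\otimes(R')^{m-p'}.
$$
Suppose that a non-zero element of $E_2^{p,q+1-p}$, with $p\geq2$, became a boundary. Then its image in $H^{q+1}(\fM(v))$ would lie in $L^{p+1}$. This would give a non-zero element of the kernel of $\kappa_v$ in degree $q+1$, which is impossible. So all differentials leaving $E^{0,q}$ vanish, and
$$
E_2^{0,q}=H^q(\fM(v))/L^1H^q(\fM(v))=(R')^q. \qedhere
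$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Fibres}]
The sheaf $R^k\!\AJ_*\ZZ$ for $M(v)$ is a direct summand of $\cF^k_v$, so part (1) follows from Proposition~\ref{p:Constant}. By Theorem~\ref{t:Stable} and Proposition~\ref{p:Fibre}, in degrees at most $N$ the map
$$
H^*(M(v))[u]\longrightarrow H^*(M_j(v))[u]
$$
is surjective, with kernel generated by $H^1(M(v))$. The coefficient of $u^0$ gives part (2). The Poincar\'e series is that of $R'$ multiplied by $1-t^2$.
\end{proof}

\subsection{Proof of Corollary~\ref{c:Fano}}
(1) Let $X=M_j(v)$ be smooth. By Theorem~\ref{t:Fibres}, $X$ is connected, $H^1(X)=0$ and $H^2(X)=\ZZ$. Since $X$ is projective, Hodge theory gives $H^1(X,\cO)=H^2(X,\cO)=0$. Therefore $\Pic(X)=\ZZ$.

The component of degree three of the odd Chern character generates $H^3(U)$. So, by Proposition~\ref{p:Fibre}, the components of degree three of $\ch(e_3),\dots,\ch(e_{12})$ form a basis of $H^3(X)$. By \eqref{Eq:Kunneth}, the component of $\ch_3(\cE)$ in $H^3(Y)\otimes H^3(X)$ is then integral and unimodular. It has Hodge type $(3,3)$. With Poincar\'e duality on $Y$, it gives an isomorphism of Hodge structures $H^3(Y)\to H^3(X)$.

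(2) The general fibre of $M(v)\to J$ is Fano, hence rationally connected. So $\pi_1(M(v))\cong\pi_1(J)$, by \cite[Th.~5.2]{Ko}. The map $\fM(v)\to\bK$ is bijective on $H^1$, and both fundamental groups are $\ZZ^{10}$; so it is bijective on $\pi_1$.

The universal cover of $\fM(v)$ is $\fM(v)\times_J\CC^5$. By Propositions~\ref{p:Constant} and~\ref{p:Fibre}, its cohomology is $R'$ in degrees at most $N$. The universal cover of $\bK$ is $BU^2\times SU^{10}$ up to homotopy, and its cohomology is $R'$. So the relative cohomology of the map between these covers vanishes in degrees at most $N$, and the relative homology vanishes in degrees at most $N-1$. The relative Hurewicz theorem gives isomorphisms on $\pi_k$ for $k\leq N-2$. \qed

\end{document}
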